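\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}
\DeclareMathOperator{\meas}{meas}

\title{\bf A lower bound of order $\e$ for the non-torus set\\
of nearly integrable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Arnol'd, Kozlov and Neishtadt conjectured that, in a generic system $h(y)+\e f(y,x)$ with $n\ge3$ degrees of freedom, the points lying on no invariant torus fill a set of measure of order $\e$. Biasco and Chierchia obtained the upper bound, up to a logarithm, for analytic natural systems. We prove the lower bound for smooth systems. For every convex $h$ and almost every $f$, with respect to a Gaussian measure on functions of arbitrarily high finite smoothness, the orbits with a positive Lyapunov exponent fill a set of measure at least $c\,\e$, and the metric entropy has exact order $\e^{3/2}$. This holds for all small $\e$ outside a set whose measure vanishes to infinite order at $0$. The proof rests on a criterion which turns hyperbolicity for logarithmically long times, on a set of small measure, into positive Lyapunov exponents.
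\end{abstract}

\section*{Introduction}

A perturbation of size $\e$ of a non-degenerate integrable Hamiltonian leaves most invariant tori in place: the surviving ones miss a set of measure $O(\sqrt\e)$ \cite{Nei,Po}. Much of that set is occupied by secondary tori, born at resonances. The points which lie on no torus at all form the {\sl non-torus set}, and the problem is to find its size.

Arnol'd, Kozlov and Neishtadt \cite[p.~285]{AKN} conjectured that, for a generic system with $n\ge3$ degrees of freedom, this set has measure of order $\e$. Their reason is that the $\sqrt\e$-neighbourhood of a double resonance has measure of order $\e$, and that the rescaled motion in it is approximated by a system
\[
\tfrac12 AP\cdot P+V(q_1,q_2) \tag{$*$}
\]
which contains no small parameter and should be chaotic on a set of positive measure.

Biasco and Chierchia \cite{BC} proved the upper bound $O(\e|\log\e|^{11n+4})$ for $\frac12|y|^2+\e f(x)$ with a generic analytic potential; see \cite{BBCZ} for convex integrable parts. The lower bound, which is what the heuristic argument actually predicts, is left there as Open Problem (iv). It is a question of another kind. Known horseshoes and diffusing orbits give no information on measure, and any gap between tori may contain islands filled with further tori.

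Chaotic sets of positive measure are known for specially built perturbations of integrable systems \cite{Ch,BT,BCI}. These constructions say nothing about a typical perturbation. For a prescribed system, the closest result is the recent proof that the standard map has positive metric entropy at large parameters \cite{OA}, made quantitative in \cite{Sl}. That proof is two-dimensional, uses the form of the nonlinearity, and starts from nearly maximal expansion on nearly all of phase space.

In this paper we prove the lower bound $c\,\e$ for almost every smooth perturbation of every convex integrable Hamiltonian. Here is an outline.

Two things are needed. The system $(*)$ must be chaotic at some double resonance, and its chaos must survive in the full system. The second point is the harder one. The approximation by $(*)$ gives expansion for a rescaled time of order $|\log\e|$ only. Later the orbit may enter regions about which nothing is known, or leave the resonance by Arnol'd diffusion, and the expansion may then be undone.

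Noise renewed at each step prevents such cancellations \cite{BXY}. Our $f$ is chosen once and for all, but its randomness acts like fresh noise at any point near which the orbit passes only once: there $f$ can be resampled in a tiny ball, without affecting the dynamics along the rest of the orbit. We show that a suitable measure of expansion is almost additive across such {\sl isolated times}. The main task is to find enough of them on every time scale. Close returns are the obstacle, as in the work of Kaloshin and Hunt \cite{KH} on periodic orbits. We prove that an extremely close return forces many moderately close ones. An orbit without isolated times is therefore very repetitive, and has a short description of Ziv--Lempel type \cite{ZL,OW}. On the other hand, an expanding orbit is very unlikely to have a short description. Thus expansion on one time scale gives isolated times on a longer one, and these give expansion on the longer scale. The outcome is Theorem~\ref{crit}. The plan of controlling cancellations scale by scale is common to \cite{OA,Sl}, but the mechanism is different.

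The same criterion settles the first point. Katok's chaotic map of the disc can be approximated, at a polynomial rate, by return maps of natural systems. It follows that $(*)$ is chaotic with a probability bounded from below (\S\ref{sec:model}). For $n\ge3$ there are infinitely many double resonances, and a zero--one law completes the argument (\S\ref{sec:main}).

\section{Results, remarks and open problems}

We first fix the terminology.

\smallskip\noindent$\bullet$ {\sl The system.} Let $h\in C^\infty(\R^n)$ have positive definite Hessian, and let $E_1$ be such that $\{h<E_1\}\ne\emptyset$ and $\{h\le E_1\}\subset\{|y|<2\}$. Any compact sublevel set can be brought into this ball by a dilation. With $\T^n=\R^n/2\pi\Z^n$, set
\[
H_\e(y,x)=h(y)+\e f(y,x),\qquad \mathcal M_\e=\{(y,x)\in\R^n\times\T^n:\ |y|\le2,\ H_\e\le E_1\}.
\]
For small $\e$ the compact set $\mathcal M_\e$ is invariant under the Hamiltonian flow $\Phi^t$.

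\smallskip\noindent$\bullet$ {\sl Exponents and tori.} Put $\lambda(z)=\limsup_{t\to\infty}t^{-1}\log\|D\Phi^t(z)\|$. A {\sl torus} is a $C^1$ invariant Lagrangian torus, of any homotopy type, on which the flow is $C^1$ conjugate to a linear flow. Along a torus $D\Phi^t$ is bounded on the tangent space, hence by duality on the normal space, so it grows at most linearly. Therefore {\sl the set $\{\lambda>0\}$ is contained in the non-torus set}.

\smallskip\noindent$\bullet$ {\sl Typical perturbations.} For an integer $s$, the {\sl Gaussian field of order $s$} on a flat torus $\cB$ is the centred Gaussian field with covariance $(1-\Delta)^{-s}$. Its real Fourier coefficients are independent, with variances proportional to $(1+|k|^2)^{-s}$. It is almost surely $C^l$ for $l<s-\frac12\dim\cB$. We regard functions on $\T^{2n}$ as functions on $\R^n\times\T^n$.

\smallskip\noindent$\bullet$ {\sl Flat sets.} A set $\mathcal X\subset(0,1)$ is {\sl flat} if $\meas(\mathcal X\cap(0,\e))=O(\e^N)$ for every $N$.

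\subsubsection*{Main results}

\begin{theorem}\label{main}
For every $n\ge3$ there is $s_0(n)$ with the following property. Let $s\ge s_0$, let $f$ be the Gaussian field of order $s$ on $\T^{2n}$, and let $D\subset\{h<E_1\}$ be a non-empty open set. Almost surely there are $c>0$ and a flat set $\mathcal X$ such that, for all small $\e\notin\mathcal X$,
\begin{equation}\label{lower}
\meas\{z\in D\times\T^n:\ \lambda(z)>0\}\ge c\,\e,\qquad
\int_{\mathcal M_\e}\lambda\,dz\ge c\,\e^{3/2}.
\end{equation}
\end{theorem}

The second inequality has a converse, valid for every perturbation.

\begin{theorem}\label{upper}
There is $l(n)$ such that, for every $f\in C^{l(n)}$, one has $\int_{\mathcal M_\e}\lambda\,dz=O(\e^{3/2})$.
\end{theorem}

We take $s_0>l(n)+n$. By Pesin's formula \cite{Pe}, the metric entropy is the mean of the sum of the positive exponents. Hence:

\begin{corollary}
For almost every $f$, and all small $\e$ outside a flat set, the non-torus set of $H_\e$ in $D\times\T^n$ has measure at least $c\,\e$, and the entropy of the flow with respect to normalised volume on $\mathcal M_\e$ lies between two positive multiples of $\e^{3/2}$.
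\end{corollary}

For natural systems no value of $\e$ has to be excluded, but reversibility leaves an alternative.

\begin{theorem}\label{natural}
Let $n\ge3$, $s\ge s_0$, and $H_\e=\frac12|y|^2+\e f(x)$, where $f$ is the Gaussian field of order $s$ on $\T^n$. Let $D$ be a non-empty open subset of the unit ball. Almost surely there is $c>0$ such that, for every small $\e$, a subset of $D\times\T^n$ of measure at least $c\,\e$ consists of points whose orbits satisfy
\[
\lambda>0\qquad\text{or}\qquad \inf_{t,t'}|y(t)+y(t')|<\e .
\]
\end{theorem}

\subsubsection*{Remarks}

($\rm R_1$) By the Cameron--Martin theorem, Theorem~\ref{main} also holds for $f_0+\theta f$, for any fixed $f_0\in C^\infty$ and any $\theta>0$, however small.

\smallskip\noindent($\rm R_2$) The precise definition of a torus hardly matters. By Pesin's formula, almost every point of $\{\lambda>0\}$ lies in no compact invariant set of zero topological entropy.

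\smallskip\noindent($\rm R_3$) The second alternative in Theorem~\ref{natural} cannot occur on a torus whose actions stay in a half-space $\{y\cdot e\ge\e\}$, $|e|=1$. When $0\notin\overline D$, this covers all tori with small oscillation of the actions, such as the primary and secondary tori of \cite{BC}.

\smallskip\noindent($\rm R_4$) Our results concern finite smoothness, and ``generic'' means almost sure. We do not prove the lower bound in the analytic class of \cite{BC}, since we use perturbations with small support. Nor do we prove an upper bound for the non-torus set in our class. The two-sided estimate obtained here is the one for the entropy.

\subsubsection*{Open problems}

(i) Extend Theorem~\ref{main} to analytic perturbations. (ii) Remove the flat set in Theorem~\ref{main} and the second alternative in Theorem~\ref{natural}. (iii) Decide whether, typically, almost every point of the non-torus set has a positive exponent.

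\section{Prerequisites}

The three lemmata of this section are elementary. They are proved in the Appendix.

\subsection{Averaging}

Let $\delta=\sqrt\e$. Given $y_0$, put $\omega=h'(y_0)$, $Q=h''(y_0)$ and $y=y_0+\delta p$. In the {\sl slow time} $\delta t$ the motion has the Hamiltonian
\begin{equation}\label{scaled}
\delta^{-2}\big(H_\e-h(y_0)\big)=\Omega\cdot p+\cK(p,x),\qquad \Omega=\omega/\delta,\qquad
\cK=\tfrac12Qp\cdot p+f(y_0,x)+O(\delta).
\end{equation}
For a lattice $\Lambda\subset\Z^n$, let $\cK_\Lambda$ be the sum of the harmonics of $\cK$ which belong to $\Lambda$. It is an average of translates of $\cK$.

\begin{lemma}\label{aver}
Let $N,\varrho\ge1$, and let $\cK$ be of class $C^{3N+n+10}$ on $\{|p|\le\varrho+1\}\times\T^n$. Suppose that $|k\cdot\Omega|\ge M^{2n+1}$ for all $k\in\Z^n\setminus\Lambda$ with $|k|\le M$. If $M$ is large, there is a symplectic embedding $\Psi$ of $\{|p|\le\varrho\}\times\T^n$, $O(1/M)$-close to the identity in $C^2$, such that, in the $C^3$ norm,
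\[
(\Omega\cdot p+\cK)\circ\Psi=\Omega\cdot p+\bar\cK+O(M^{-N}),\qquad
\bar\cK=\bar\cK_\Lambda=\cK_\Lambda+O(1/M).
\]
The constants depend only on $n$, $N$, $\varrho$ and the norm of $\cK$.
\end{lemma}

\subsection{Hyperbolicity for finite times}

Let $s_1\ge s_2$ denote the two largest singular values. We call matrices $A_0,A_1,\dots$ {\sl $b$-aligned} if
\[
s_1(A_i)\ge b^{10},\qquad s_2(A_i)\le b,\qquad \|A_{i+1}A_i\|\ge b^{-1}\|A_{i+1}\|\,\|A_i\| .
\]
These are the hypotheses of the avalanche principle of Goldstein and Schlag \cite{GS}, of which we need a nonlinear form.

\begin{lemma}\label{aval}
Let $A_0,\dots,A_{j-1}$ be $b$-aligned, with $b$ large. Let $P_i:U\to\R^m$ be $C^1$ maps on a ball $U\subset\R^m$, with $\|DP_i-A_i\|\le1$. Let $\mathcal T$ be the set of $w$ for which all the points $w_0=w$, $w_{i+1}=P_i(w_i)$ lie in $U$. Then, for every $\varrho>0$,
\[
\varrho^{-m}\int_{\mathcal T\cap\{|w|\le\varrho\}}(\varrho/|w_j|)^{1/2}\,dw\le C_m\, b^{-4j}.
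\]
\end{lemma}

\begin{lemma}\label{persist}
Let $\phi^t$, with $t$ real or integer, be a smooth volume preserving system, and $\cP$ a relatively compact invariant set of positive volume. Let $B^t$ be a continuous linear cocycle whose first exponent is at least $\lambda_0>0$, and whose second exponent is at most $0$, almost everywhere on $\cP$. Let a compact group of volume preserving isometries, possibly trivial, commute with $\phi$ and preserve $\cP$ and $B$. For every $L$ there is $t_0$ such that the following holds for $t\ge t_0$.

Let $F$ be an injective volume preserving map and $A$ a matrix function. Suppose that, on $\cP$, the map $F$ is $e^{-t}$-close to $\phi^t$ composed with an element of the group, and that $A$, $A\circ F$, $(A\circ F)A$ are $e^{-t}$-close to $B^t$, $B^t\circ\phi^t$, $B^{2t}$. Then, for $z$ in a subset of $\cP$ of at least half its volume, the matrices $A(F^iz)$, $0\le i\le L$, are $e^{\lambda_0t/20}$-aligned.
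\end{lemma}

\subsection{Two classical theorems}\label{classical}

{\sl Katok's theorem} \cite{Ka}. There is a $C^\infty$ area preserving diffeomorphism of the closed unit disc which agrees with the identity to infinite order on the boundary and has non-zero Lyapunov exponents almost everywhere.

\smallskip\noindent{\sl The twist theorem} \cite{Mo,Ru}. An exact area preserving map of an annulus, close enough in $C^5$ to a given smooth integrable twist map, has an essential invariant circle.

\section{From finite-time hyperbolicity to positive exponents}\label{sec:crit}

This section contains the main argument.

\subsection*{Setting and statement}

Let $d\ge2$, $m=2d-2$, and let $s\ge d+6$ be an integer. Let $\mathsf T$ be a flat $d$-torus from a fixed compact family, and $R$ a large parameter. In this section $C$ denotes constants which depend only on $d$ and on the family. On $\R^d\times\mathsf T$ consider
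\[
H=H_0+\sigma\, g\circ\pi,\qquad \sigma\ge1/R .
\]
Here $H_0$ is deterministic, $g$ is the Gaussian field of order $s$ on a torus $\cB$, and we are in one of two cases:
\begin{itemize}
\item[(I)] $\mathsf T=\T^d$, $\cB=\T^{2d}$ and $\pi(y,x)=(y\bmod2\pi,x)$;
\item[(II)] $\cB=\mathsf T$, $\pi(y,x)=x$ and $H_0=\frac{\mathsf a}2|y|^2+V_0(x)$, with $1\le\mathsf a\le R$.
\end{itemize}
Write $z_t=(y_t,x_t)=\Phi^t(z)$. The point $z$ is {\sl tame} if $\|H\|_{C^5(\{|y|\le3\})}\le R$ and, for all $t,t'\in\R$,
\[
|y_t|\le2,\qquad |\dot x_t|\ge1/R,\qquad \sup_{|\theta|\le1}\|D\Phi^\theta(z_t)\|\le R,\qquad
\text{and, in case (II),}\quad |y_t+y_{t'}|\ge1/R .
\]
The tame points form a random compact invariant set $X$. Put $\tau=R^{-4}$. Two facts about tame orbits will be used throughout.
\begin{itemize}
\item[(F1)] During a time $100\tau$, the vectors $\dot z_t$ and $\dot x_t$ are constant up to a relative error $C/R$. Indeed, $|\ddot z_t|\le CR^2$.
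\item[(F2)] The orbit of a point $z'$ under a Hamiltonian $H'$ satisfies
$|z'_t-z_t|\le R^{C(1+|t|)}(|z'-z|+\|H'-H\|_{C^1})$, as long as the right side is at most $R^{-C}$. At such $z'$ the first two derivatives of $\Phi^t$ are bounded by $R^{C(1+|t|)}$. This is variation of constants along $z_t$.
\end{itemize}

Let $\mu$ be the Liouville measure on an energy level. For tame $z$, let $S_z$ be the set of points $w$ of its energy level with $|w-z|\le R^{-C}$ and $w-z\perp\dot z$. We write $|w|$ for $|w-z|$. The section $S_z$ has dimension $m$. Its symplectic volume $\nu$ is comparable to Euclidean volume and is preserved by the holonomies (Poincar\'e maps) along the orbit. Locally $d\mu=dt\,d\nu$.

Let $i\le j$ be integers and $u\ge C$. For $w\in S_{z_i}$, let $w_l\in S_{z_l}$ be its images under holonomy. The {\sl tube} $\mathcal T$ is the set of $w$ with $|w_l|\le R^{-u}$ for all integers $l\in[i,j]$. Define
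\begin{equation}\label{gamma}
I_\varrho=\varrho^{-m}\int_{\mathcal T\cap\{|w|\le\varrho\}}\Big(\frac{\varrho}{|w_j|}\Big)^{1/2}d\nu(w),\qquad
\cE_u[i,j]=\sup_{\varrho>0}I_\varrho,\qquad \gamma_u[i,j]=-\log_R\cE_u[i,j].
\end{equation}
The number $\gamma_u$ is our measure of expansion. Negative moments of the distance between two orbits play a similar role for stochastic flows \cite{BS}. We record three properties.
\begin{itemize}
\item[(E1)] $\gamma_u$ is non-decreasing in $u$, and $\gamma_u\ge-1$. Indeed, $w\mapsto w_j$ preserves volume, so $I_\varrho\le C$.
\item[(E2)] The points of the energy level whose orbits follow $z_t$ within $R^{-u-C}$ during $[i,j]$ form a set of $\mu$-measure at most $\cE_u[i,j]$. Indeed, they project along the flow into $\mathcal T$, and $\nu(\mathcal T)\le I_{R^{-u}}$.
\item[(E3)] For $\varrho\le R^{-u-C(j-i+1)}$, $I_\varrho$ is comparable to $\int_{|w|\le1}|Pw|^{-1/2}dw$, where $P$ is the linearised holonomy. This follows from (F2). In particular, $\log_R\|D\Phi^{j-i}(z_i)\|\ge2\gamma_u[i,j]-1$.
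\end{itemize}

\begin{theorem}\label{crit}
There is $\beta\ge1/(C\log s)$ with the following property. For every small $\chi>0$ and every $N\ge1$ there are $L$ and $R_0$ such that, for $R\ge R_0$, the following holds with probability at least $1-R^{-N}$.

Let $G\subset X$ be measurable, let $\sm\in[1/R,1]$, and suppose that
\begin{itemize}
\item[\rm(H1)] on $G$, one has $\gamma_{1/\chi}[i,j]\ge\chi(j-i)-1/\chi$ for all $0\le i\le j\le L$;
\item[\rm(H2)] the union of the sets $\Phi^{-i}G$ over the integers $0\le i\le\sm^{-2/\beta}$ has volume at most $\sm$.
\end{itemize}
Then, for every measurable invariant set $Y\subset X$,
\begin{equation}\label{concl}
\int_Y\lambda\,dz\ \ge\ C^{-1}\chi^2\,\big(\meas(G\cap Y)-\sm/N\big)\log R .
\end{equation}
\end{theorem}

The event does not depend on $G$, $\sm$ or $Y$, which may therefore be chosen after $g$ is known. Taking $Y=X\cap\{\lambda=0\}$, one sees that $\lambda>0$ on $G$ outside a set of volume $\sm/N$. We shall check (H1) as follows.

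\begin{lemma}\label{check}
Let $z$ be tame and $\alpha\ge1$. Suppose that the sections $S_{z_i}$, $0\le i\le L$, have charts centred at $z_i$ which, together with their inverses, have $C^2$ norm at most $R^\alpha$ on balls of radius $R^{-\alpha}$. Suppose that in these charts the linearised holonomies $S_{z_i}\to S_{z_{i+1}}$ are $b$-aligned, with $b\ge R^{1/\alpha}$. Then, for large $R$, {\rm(H1)} holds at $z$ with a $\chi$ depending only on $\alpha$ and $C$.
\end{lemma}
\begin{proof}
If $u\ge C\alpha$, then by (F2) the derivatives of the holonomies vary by at most $1$ on a ball containing the tube. Lemma~\ref{aval} gives $\cE_u[i,j]\le R^{C\alpha}b^{-4(j-i)}$.
\end{proof}

\subsection*{Proof of Theorem \ref{crit}}

There are five steps. Step 1 describes the resampling at an isolated time. Steps 2, 3 and 4 deduce three properties of typical orbits. Step 5 is a deterministic induction on the time scale.

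In Steps 1--4 we fix an energy $E$, and we measure sets $\mathcal A$ of pairs $(g,z)$ by
\[
\QQ(\mathcal A)=\mathbb E\ \mu\{z\in X:\ H(z)=E,\ (g,z)\in\mathcal A\}.
\]
This measure is invariant under the flow, and its total mass is at most $R^C$.

\subsubsection*{Step 1: Resampling at an isolated time}

Let $r\le R^{-C}$, with $C$ large, and put $a=r^8$. A time $t\in I$ is {\sl $r$-isolated in the interval $I$} if $|z_t-z_{t'}|>r$ for all $t'\in I$ with $|t'-t|\ge\tau$.

Fix an $a^2$-dense set of at most $r^{-C}$ {\sl centres} in $\cB$. The {\sl gate} of a centre $c$ is $\pi^{-1}B(c,a)$. The orbit {\sl crosses $c$ cleanly in $I$ at time $t^*$} if $\pi z_{t^*}\in B(c,a^2)$, and $\pi z_t\notin B(c,10a)$ for all $t\in I$ with $|t-t^*|\ge\tau$.

\begin{lemma}\label{clean}
Let $z$ be tame, $|I|\le r^{-1/2}$, and let $t$ be $r$-isolated in $I$. Then some centre is crossed cleanly in $I$ at a time $t^*$ with $|t^*-t|\le\tau/2$.
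\end{lemma}
\begin{proof}
In case (I) take $t^*=t$. In case (II) consider the passages of $x_{t'}$, $t'\in I$, through $B(x_t,r^3)$. By (F1) there are at most $1/r$ of them. Along each, the direction of motion varies by at most $R^Cr^3\le r^2$.

In a passage other than the one containing $t$, we have $|y_{t'}-y_t|\ge r/2$ by isolation, $|y_{t'}+y_t|\ge1/R$ by tameness, and $\big||y_{t'}|-|y_t|\big|\le r^2$ by conservation of energy. So its line of motion makes an angle at least $r/C$ with that of the main passage. The points of the main passage within $r^7$ of it thus have length at most $Cr^6$. These lengths add up to at most $Cr^5\ll r^3$. Hence some $x_{t^*}\in B(x_t,r^3/2)$ on the main passage is at distance at least $r^7$ from all the others. Take the centre nearest to it.
\end{proof}

Fix a smooth radial function $\psi\ge0$ supported in the open unit ball of $\R^{\dim\cB}$, with $\psi(0)>0$. Let $\Theta$ be the space of products of $\psi$ with polynomials of degree at most $4$. Given finitely many centres at mutual distance at least $9a$, write
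\[
g=g^\perp+\sum_c\xi_c\big((\cdot-c)/a\big),\qquad \xi_c\in\Theta ,
\]
by orthogonal projection for the Cameron--Martin form $\int\varphi\,(1-\Delta)^s\varphi$. Since $s$ is an integer, functions with disjoint supports are orthogonal. So $g^\perp$ and the $\xi_c$ are independent. The form is $O(a^{-2s}|\xi|^2)$ on $\xi((\cdot-c)/a)$, so the density of $\xi_c$ is at most $r^{-Cs}$. Freezing $g^\perp$ fixes $H$, the energy level and $\mu$ outside the gates.

\begin{lemma}\label{kick}
There is $K\le Cs$ with the following property. Freeze $g^\perp$, and fix a centre $c$, a point $z$ and a time $0<\vartheta\le3$. Let $\Xi$ be the set of $\xi_c$ such that, for some values of the other $\xi_{c'}$, the point $z$ is tame, and its orbit in $[0,\vartheta]$ avoids the other gates and crosses $c$ cleanly at a time in $[2\tau,\vartheta-2\tau]$. On $\Xi$ the point $z_\vartheta$ is a function of $\xi_c$, and
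\begin{equation}\label{one}
\PP(\xi_c\in\Xi,\ z_\vartheta\in dz')\le r^{-K}\mu(dz').
\end{equation}
If there is only one gate, and $w\in S_z$ satisfies $0<|w|\le r^{20}$, then its image $w_\vartheta\in S_{z_\vartheta}$ satisfies
\begin{equation}\label{two}
\PP(\xi_c\in\Xi,\ z_\vartheta\in dz',\ w_\vartheta\in dw')\le r^{-K}|w|^{-m}\,\mu(dz')\,\nu(dw').
\end{equation}
\end{lemma}
\begin{proof}
Take $\xi^0\in\Xi$, with its Hamiltonian $H^0$ and its crossing point $z^*=(y^*,x^*)$. For $\xi\in\Xi$, the Hamiltonian on $\pi^{-1}B(c,5a)$ differs from $H^0$ by $\sigma(\xi-\xi^0)((\cdot-c)/a)$. This difference has $C^2$ norm at most $2R$, so $\sigma|\xi-\xi^0|\le CRa^2$.

We magnify the gate. In case (I) put $(\mathrm Y,\mathrm X)=(z-c)/a$, divide the Hamiltonian by $a|\nabla H^0(z^*)|$, and apply a unitary rotation. In case (II) put $\mathrm X=(x-c)/a$, $\mathrm Y=y/|y^*|$, divide by $\mathsf a|y^*|^2$, and rotate $y^*$ to the first axis. Up to a constant, and up to a term of $C^5$ norm $O(a^{1/2})$ which does not depend on $\xi$, the Hamiltonian becomes
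\[
\text{(I)}\quad \mathrm Y_1+\theta(\mathrm Y,\mathrm X),\qquad\qquad
\text{(II)}\quad \tfrac12|\mathrm Y|^2+\theta(\mathrm X).
\]
Here $\theta\in\Theta$ is a multiple of $\xi-\xi^0$. It satisfies $|\theta|\le a^{1/2}$ on $\Xi$, and its density is at most $r^{-Cs}$.

On the sections $\mathrm X_1=\pm2$ of the energy level we use the coordinates $\zeta=(\mathrm Y_\perp,\mathrm X_\perp)\in\R^m$. The orbits of $z$ and $w$ reach $\mathrm X_1=-2$ at points $\zeta_-,\zeta'_-=O(a^{1/2})$, which do not depend on $\theta$. Let $\zeta_+,\zeta'_+$ be the exit points on $\mathrm X_1=2$, and $t_+$ the transit time of the first orbit. Consider the map
\begin{equation}\label{subm}
\theta\longmapsto\Big(t_+,\ \zeta_+,\ \frac{\zeta'_+-\zeta_+}{|\zeta'_--\zeta_-|}\Big)\in\R^{1+2m}.
\end{equation}
The last component is an average of the derivative of the transit map, applied to the unit vector $W$ in the direction of $\zeta'_--\zeta_-$. Hence, on the ball $|\theta|\le a^{1/2}$, the derivative of \eqref{subm} is $O(a^{1/2})$-close to the linear map $\mathcal L_W$ obtained for the exact models at $\theta=0$, along the axis $\mathrm X_1=t$, $\zeta=0$, with the last component linearised. We claim that $\mathcal L_W$ is onto.

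In case (I), $\theta=\psi \mathrm Y_1$ changes $t_+$ alone, and the products of $\psi$ with linear forms in $\zeta$ move $\zeta_+$ in any direction. For a symmetric matrix $S$, the choice $\theta=\frac12\psi\,S\zeta\cdot\zeta$ does not affect the axis. It changes the last component by $(\int\psi\,dt)\,JSW$, where $J$ is the symplectic matrix, and this is an arbitrary vector.

In case (II), $\theta=\psi$ changes $t_+$ alone. The free transversal motions are the affine functions of $t$. A transversal force $\varphi(t)$ changes the two coefficients of the outgoing motion by $\int\varphi$ and $-\int t\varphi$. So a linear family of forces produces every change, unless some affine $\eta(t)\not\equiv0$ is orthogonal to all of them. The functions $\theta=\psi\mathrm X_1^j\mathrm X_i$, with $j\le1<i$, therefore move $\zeta_+$ in any direction. The functions $\theta=\frac12\psi\mathrm X_1^j\,S\mathrm X_\perp\cdot\mathrm X_\perp$, $j\le2$, do not affect the axis. They exert the forces $-\psi t^jS\alpha(t)$ on the linearised motion $\alpha(t)\not\equiv0$ determined by $W$. If $\eta$ is orthogonal to these forces, then the quadratic polynomial $\eta(t)\cdot S\alpha(t)$ vanishes identically for every symmetric $S$, whence $\eta\equiv0$. This proves the claim.

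By compactness, the surjectivity is uniform in $W$. So \eqref{subm} sends Lebesgue measure on the ball to a measure of density at most $C$. After the exit, the motion does not depend on $\theta$ and preserves $\mu$ and $\nu$. Undoing the magnification costs a factor $r^{-C}$, and $|\zeta'_--\zeta_-|\ge R^{-C}|w|$. This gives \eqref{two}. Omitting the last component gives \eqref{one}.
\end{proof}

From now on $K_1=2K+C$, with $C$ large.

\subsubsection*{Step 2: Expansion is almost additive at isolated times}

Let $T$ be a large integer, and put
\[
r(T)=R^{-T^{1/4}},\qquad u(T)=20\,T^{1/4}.
\]
A {\sl step} is an interval $[l,l+1]$ with $l$ an integer. It is {\sl isolated in an interval $B$ of length $T$} if it contains a time which is $r(T)$-isolated in $B$.

\begin{lemma}\label{add}
Outside a set of $\QQ$-measure $r(T)$ the following holds. If $0\le i\le l-1$, $l+2\le j\le T$, and the step $[l,l+1]$ is isolated in $[0,T]$, then, with $u=u(T)$,
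\[
\gamma_u[i,j]\ge\gamma_u[i,l-1]+\gamma_u[l+2,j]-K_1T^{1/4}.
\]
\end{lemma}
\begin{proof}
Let $r=r(T)$, so that the tubes have radius $r^{20}$. Fix $i,l,j$, a radius $\varrho$ and a centre $c$. Consider the event that $c$ is crossed cleanly in $[0,T]$ within $\tau/2$ of the step $[l,l+1]$. Freeze $g^\perp$ and $z_i$.

On this event the tubes over $[i,l-1]$ and $[l+2,j]$ avoid the gate. So $\cE'=\cE_u[i,l-1]$ does not depend on $\xi_c$, and $\cE''=\cE_u[l+2,j]$ depends on $\xi_c$ only through $z_{l+2}$. Fix $w$ in the first tube, and put $\varrho'=|w_{l-1}|$. Then $|w_{l+2}|\le R^C\varrho'$. By \eqref{two}, applied at $z_{l-1}$ with $\vartheta=3$, and by the definition of $\cE''$,
\[
\mathbb E_{\xi_c}\Big[\frac1{\cE''}\Big(\frac\varrho{|w_j|}\Big)^{1/2};\ \text{the event holds and } w\in\mathcal T\Big]
\le r^{-K}R^C\Big(\frac{\varrho}{\varrho'}\Big)^{1/2},
\]
where $\mathcal T$ is the tube over $[i,j]$. Now integrate over $w$, $z_i$ and $g^\perp$. We find that the $\QQ$-integral of $I_\varrho/(\cE'\cE'')$ over the event is at most $r^{-K}R^C$.

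The quantity $I_\varrho$ decreases for $\varrho\ge r^{20}$. By (E3), its supremum is therefore comparable to its maximum over a fixed set of at most $1/r$ dyadic radii. Altogether there are at most $r^{-C}$ choices of $i,l,j,\varrho,c$. Lemma~\ref{clean} and Markov's inequality give $\cE_u[i,j]\le r^{-K_1}\cE'\cE''$ outside a set of measure $r$.
\end{proof}

\subsubsection*{Step 3: A very close return forces many returns}

\begin{lemma}\label{hier}
Let $r_0\le R^{-C}$, $T\le r_0^{-1/2}$ and $r_k=r_0^{K_1^k}$. Outside a set of $\QQ$-measure $2r_0$ the following holds for every $k$. If $t$ is not $r_k$-isolated in $[0,T]$, then there are $2^k$ times in $[0,T]$, at mutual distance at least $\tau$, at which the orbit is within $3r_0$ of $z_t$.
\end{lemma}
\begin{proof}
Let $r\le r_0$. We claim that, outside a set of measure $r$, the following is true:
\begin{quote}
if $0\le t_1\le t_2-\tau$, $t_2\le T$ and $|z_{t_1}-z_{t_2}|\le r^{K_1}$, then $|z_{t_3}-z_{t_1}|\le r/2$ for some $t_3\in[t_1+\tau,t_2-\tau]$.
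\end{quote}
Suppose that there is no such $t_3$. By (F1), $t_2-t_1\ge100\tau$. The time $t_1+5\tau$ is $r^2$-isolated in $[t_1,t_2]$, since a time $t'$ violating this would provide $t_3=t'-5\tau$. Round $t_1$ up, and $t_2$ down, to multiples of $r^{K_1}$. Then $|z_{t_1}-z_{t_2}|\le CRr^{K_1}$, and Lemma~\ref{clean}, with $r^2$ in place of $r$, gives a clean crossing near $t_1+5\tau$.

Fix the rounded times and the centre, and freeze $g^\perp$ and $z_{t_1}$. By \eqref{one}, the point $z_{t_1+10\tau}$ has density at most $r^{-2K}$. From then until $t_2$ the orbit avoids the gate, so it is moved by a $\mu$-preserving map which does not depend on $\xi_c$. The event thus has measure at most $R^Cr^{-2K}r^{(2d-1)K_1}$. There are at most $r^{-2K_1-C}$ choices of the times and the centre, and $2d-1\ge3$. The claim follows.

Apply the claim to all the $r_k$. A loop which closes within $r_k$ then splits into two loops which close within $r_{k-1}$, each lasting at least $\tau$. After $k$ splittings we have $2^k$ loops. Their endpoints are within $r_k+\sum_{j<k}r_j\le3r_0$ of $z_t$.
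\end{proof}

\subsubsection*{Step 4: Expansion forces isolated times}

Put $\kappa=1/(50\log_2K_1)$ and $v(T)=T^{1/7}$.

\begin{lemma}\label{compress}
Let $T$ be large in terms of $d$ and $s$. Outside a set of $\QQ$-measure $R^{-T^{1/5}}$ the following holds. Let $J_i=[t_i^-,t_i^+]\subset[0,T]$, $1\le i\le q\le T^{2/3}$, be intervals with integer endpoints. Suppose that, for $i\ge2$, one has $t_{i-1}^+\le t_i^--3$, and the step $[t_i^--2,t_i^--1]$ contains a time which is $r(T)$-isolated in $[t_1^-,t_q^+]$. Let $\mathsf n$ be the number of steps in $J=\bigcup J_i$ which are isolated in $[0,T]$. Then
\begin{equation}\label{incompr}
\sum_i\gamma_{v(T)}(J_i)\le C_0\,\mathsf n+T^{1-\kappa},
\end{equation}
where $C_0$ depends only on $d$ and the family of tori.
\end{lemma}
\begin{proof}
Put $r=r(T)$, $v=v(T)$, $\ell=\lceil T^{1/5}\rceil$, $\eta=R^{-2v}$, and $r_0=R^{-C\ell}$ with $C$ large. Let $k$ be the largest integer with $r_k\ge r$. Then $K_1^k\ge T^{1/25}$, that is, $2^k\ge T^{2\kappa}$. We discard the exceptional set of Lemma~\ref{hier}.

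\smallskip\noindent{\sl (a) Few times are new.}
Call $t\in J$ {\sl new} if there is no $t'\in J$ with $t'\le t-\tau$ and $|z_t-z_{t'}|\le30r_0$. Among the points $z_t$, with $t$ new and not $r$-isolated in $[0,T]$, choose a maximal $10r_0$-separated set. Near one of the chosen points the speed is nearly constant; call it $\mathsf v$. By Lemma~\ref{hier}, during $[-1,T+1]$ the orbit spends a time at least $2^kr_0/(2\mathsf v)$ in the ball of radius $4r_0$ about that point. These balls are disjoint.

On the other hand, two new times spent in the concentric ball of radius $10r_0$ differ by less than $\tau$, hence by at most $Cr_0/\mathsf v$. Summing over the balls, we see that the new times which are not isolated have measure at most $CT2^{-k}$. So all the new times have measure at most $\mathsf n+CT^{1-2\kappa}$.

\smallskip\noindent{\sl (b) A short code.}
Divide each $J_i$ into {\sl cells} of length $\ell$ and a shorter remainder. A cell is new if all its times are new. Every other cell contains a time $t$ with a time $t'$ as in (a); call $t-t'$ its {\sl lag}. The {\sl code} of the orbit consists of:
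\begin{itemize}
\item the intervals $J_i$, and the centres $c_2,\dots,c_q$ given by Lemma~\ref{clean} at the $q-1$ isolated times;
\item the point $z_t$, to precision $r_0$, at each endpoint of each $J_i$ and at the beginning of each new cell;
\item for each cell, either the information that it is new, or its lag to precision $\eta$.
\end{itemize}
By (a), for a given $\mathsf n$, the logarithm in base $R$ of the number of codes is at most
\[
CqT^{1/4}+Cq\ell+C(\mathsf n+T^{1-2\kappa})+CvT/\ell\ \le\ C_0\,\mathsf n+\tfrac14T^{1-\kappa}.
\]

\smallskip\noindent{\sl (c) The code determines the orbit.}
Fix a code and freeze $g^\perp$ for its centres, which are $9a$ apart because the crossings are clean. Let $z_t$ and $z^*_t$ be tame orbits with this code, for two values $\xi$ and $\xi^*$ of the remaining variables. The two Hamiltonians differ by a function supported in the gates, of $C^2$ norm at most $2R$. Its $C^1$ norm is therefore at most $CRa\le r_0$.

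Put $e(t)=|z_t-z_t^*|$. By (F2), $e\le\eta$ on the new cells, and at all times within $2\ell$ of an endpoint of some $J_i$. On any other cell, with recorded lag $\Delta\ge\tau/2$, (F2) gives $|z_t-z_{t-\Delta}|\le CR\eta$, and likewise for $z^*$. Hence $e(t)\le e(t-\Delta)+CR\eta$ there. The time $t-\Delta$ lies again in a cell, or within $2\ell$ of an endpoint. This recursion ends after at most $CT/\tau$ iterations. So $e\le CR^5T\eta\le R^{-v-C}$ on $J$.

\smallskip\noindent{\sl (d) Each code is improbable.}
Fix $\mathsf n$ as well, and consider the orbits with this code which violate \eqref{incompr}. If there are any, let $(\xi^*,z^*)$ be one of them. Let $Y_i$ be the set described in (E2) for $z^*$ on $J_i$, with $u=v$. Then
\[
\prod_i\mu(Y_i)\le R^{-C_0\mathsf n-T^{1-\kappa}}.
\]
Any other such orbit avoids the gates during $J_i$, so on $J_i$ it is also an orbit for $\xi^*$. By (c), $z_{t_i^-}\in Y_i$ for every $i$.

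The point $z_{t_i^--3}$ is determined by $z_{t_1^-}$ and $\xi_{c_2},\dots,\xi_{c_{i-1}}$. We may therefore integrate successively over $\xi_{c_q},\dots,\xi_{c_2}$, using \eqref{one} with $\vartheta=3$, and finally over $z_{t_1^-}\in Y_1$. The measure of our event is at most
\[
r^{-Kq}\prod_i\mu(Y_i)\le R^{-C_0\mathsf n-\frac34T^{1-\kappa}}.
\]
It remains to sum over the codes and over $\mathsf n\le T$, and to add the measure $2r_0$ discarded at the start.
\end{proof}

\subsubsection*{Step 5: Induction on the time scale}

Let $T_j=2^{\lceil b(1+\kappa/2)^j\rceil}$, where $b$ is large in terms of $d,s,\chi,N$. Let $j_0$ be the least integer with $(1+\kappa/2)^{j_0}\ge2$. Put
\[
L=T_{j_0},\qquad W_j=T_{j-j_0},\qquad \beta=\kappa/5 .
\]
Then
\begin{equation}\label{scales}
T_j^{0.49}\le W_j\le2T_j^{1/2},\qquad \frac{T_j}{T_{j-1}}\le2T_j^{\kappa/2},\qquad
\frac{W_{j-1}}{W_j}\le4T_j^{-0.24\kappa},\qquad u(W_j)\le v(T_j).
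\end{equation}
Let $Z_j$ be the set of tame points, of any energy, for which the conclusion of Lemma~\ref{add} or Lemma~\ref{compress} fails with $T=T_j$. Integrate over $|E|\le R$ and use Markov's inequality. With probability at least $1-R^{-N}$,
\begin{equation}\label{event}
\sum_{j\ge j_0}\meas Z_j\le R^{-2}.
\end{equation}
This is the event of Theorem~\ref{crit}. The rest of the proof is deterministic.

A {\sl $T$-block} is an interval $[iT,(i+1)T]$, $i\ge0$. For $z\in X$ we construct sets of steps $A_{j_0}\supset A_{j_0+1}\supset\cdots$. We write $\#_jI$ for the number of steps of $A_j$ contained in $I$. For every $T_j$-block $B$ we require:
\begin{itemize}
\item[(a$_j$)] $\gamma_{u(T_j)}(I)\ge\chi\,\#_jI-1/\chi$ for every interval $I\subset B$ with integer endpoints;
\item[(b$_j$)] every $W_j$-block in $B$ which contains a step of $A_j$ contains a step isolated in $B$.
\end{itemize}

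{\sl The first level.} If the orbit is in $G\setminus Z_{j_0}$ at the beginning of an $L$-block, we put into $A_{j_0}$ all the steps isolated in that block. From other blocks we take nothing. Then (b$_{j_0}$) is clear, and (H1) gives (a$_j$) for all $j\le j_0$, if we set $A_j=A_{j_0}$ for these $j$. By Lemma~\ref{compress} with $q=1$, a block of the first kind contributes at least $\chi L/(2C_0)$ steps.

{\sl The inductive step.} Let $j>j_0$, and write $T,T',W,W'$ for $T_j,T_{j-1},W_j,W_{j-1}$. Let $B$ be a $T$-block. If the orbit is in $Z_j$ at its beginning, we remove all its steps from $A_{j-1}$. Otherwise we make two removals.

First, call a $W$-block {\sl lost} if it contains no step isolated in $B$, and remove all steps in lost blocks. Let $A'$ be what remains. This ensures (b$_j$). To count the removed steps, fix a $T'$-block $B'\subset B$. In each lost block $[t^-,t^+]\subset B'$ containing a step of $A_{j-1}$, let $[l,l+1]$ be the first step isolated in $B'$, and take the interval $[l+2,t^+-1]$ if it is not empty. By (b$_{j-1}$), at most $W'+3$ steps of $A_{j-1}$ in the lost block lie outside this interval.

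These intervals $J_i$ satisfy the hypotheses of Lemma~\ref{compress} for $B$, with $\mathsf n=0$, because $r(T)\le r(T')$ and their convex hull lies in $B'$. By (a$_{j-j_0}$) and \eqref{scales},
\[
\gamma_{v(T)}(J_i)\ge\gamma_{u(W)}(J_i)\ge\chi\,\#_{j-1}J_i-1/\chi .
\]
Apply \eqref{incompr} and sum over $B'$. The number of steps removed from $B$ is at most
\[
\frac T{T'}\cdot\frac{T^{1-\kappa}}\chi+\frac TW\,(W'+3+\chi^{-2})\le\tfrac12T^{1-\beta}.
\]

Second, in each $T'$-block remove the first $8W$ and the last $8W$ steps of $A'$, or all of them if there are fewer. This removes at most $16WT/T'\le\frac12T^{1-\beta}$ steps. What remains is $A_j$.

We check (a$_j$). If $I$ lies in one $T'$-block, it follows from (a$_{j-1}$) and (E1). Otherwise the $T'$-blocks cut $I$ into parts, each sharing an endpoint with its block. Let $I'$ be a part which contains a step of $A_j$. It then contains at least $\#_jI'+8W$ steps of $A'$. Among the $W$-blocks containing these steps, take the third and the third from the last. Both lie in $I'$, and they contain steps $[l,l+1]$ and $[l',l'+1]$ isolated in $B$. At most $7W$ steps of $A'$ in $I'$ lie outside $[l+2,l'-1]$. So (a$_{j-1}$) gives
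\[
\gamma_{u(T)}[l+2,l'-1]\ge\chi\,\#_jI'+\chi W-1/\chi .
\]
Cut $I$ at all the steps so chosen, applying Lemma~\ref{add} repeatedly, and use $\gamma\ge-1$ on the remaining pieces. Since $\chi W\ge1/\chi+2K_1T^{1/4}+1$, we obtain (a$_j$).

{\sl Conclusion.} Let $G^T=\bigcup_{0\le i<T}\Phi^{-i}G$ and $\alpha_j=T_j^{-1}\int_Y\#_j[0,T_j]\,dz$. The construction in a block depends only on the point of the orbit at its beginning. Nothing is removed from $[0,T_j]$ unless $z\in G^{T_j}$. By invariance of $Y$ and of the volume,
\[
\alpha_{j_0}\ge\frac\chi{2C_0}\meas(G\cap Y)-\meas Z_{j_0},\qquad
\alpha_j\ge\alpha_{j-1}-T_j^{-\beta}\meas G^{T_j}-\meas Z_j .
\]
We have $T^{-\beta}\meas G^T\le C\sm\,T^{-\beta/2}$ for every $T$. For $T\le\sm^{-2/\beta}$ this follows from (H2), and for larger $T$ from $\meas X\le C$. Hence, for large $b$ and $R$, \eqref{event} gives
\[
\alpha_j\ge\frac\chi{2C_0}\big(\meas(G\cap Y)-\sm/N\big)\qquad\text{for all } j\ge j_0 .
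\]
By (a$_j$) and (E3), $\log_R\|D\Phi^{T_j}(z)\|\ge2\chi\,\#_j[0,T_j]-3/\chi$. Integrate over $Y$, divide by $T_j$, and let $j\to\infty$. The subadditive ergodic theorem gives \eqref{concl}. Finally, $K_1\le Cs$, so $\beta\ge1/(C\log s)$. \qed

\section{Chaos in the parameter-free system}\label{sec:model}

\begin{proposition}\label{model}
Fix a real $s'\ge12$, a number $C_*\ge1$, and a compact family of flat two-dimensional tori. There is $p_0>0$ with the following property. Let $V$ be a centred stationary Gaussian field on one of these tori, whose Fourier coefficients with $k\ne0$ have variances between $C_*^{-1}|k|^{-2s'}$ and $C_*|k|^{-2s'}$. Then, with probability at least $p_0$, the flow of $\frac12|p|^2+V(q)$ has $\lambda>0$ on a set of positive volume.
\end{proposition}

\begin{proof}
{\sl A map of the plane.} Let $\phi$ be an area preserving diffeomorphism of $\R^2$, supported in $|\zeta|\le4$, which is Katok's map on the unit disc and an integrable twist map on $2\le|\zeta|\le3$. Compactly supported area preserving diffeomorphisms of an open disc are Hamiltonian, by Smale's theorem \cite{Sm} and Moser's isotopy argument. So $\phi$ is the time-$2\pi$ map of a smooth Hamiltonian $\mathcal G(\theta,\zeta)$, $2\pi$-periodic in the time $\theta$ and supported in $|\zeta|<5$. Fourier inversion in polar coordinates gives
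\[
\mathcal G(\theta,\zeta)=\frac1{2\pi}\int_0^{2\pi}w(\theta,\alpha,\zeta\cdot e_\alpha)\,d\alpha,\qquad
w(\theta,\alpha,\mathrm Q)=\frac1{2\pi}\,\mathrm{Re}\int_0^\infty\widehat{\mathcal G}(\theta,\varrho e_\alpha)\,e^{i\varrho\mathrm Q}\varrho\,d\varrho ,
\]
where $e_\alpha=(\cos\alpha,\sin\alpha)$. The function $w$ is smooth.

\smallskip\noindent{\sl A potential which imitates it.} After a rotation and a bounded dilation, $(2\pi,0)$ is a shortest period of the torus. For a large integer $M$, put $\mathrm Q=M^2q_2$, $\mathrm P=Mp_2$, and
\[
V_M(q)=M^{-2}\psi_0(\mathrm Q)\Big(\tfrac12\mathrm Q^2+M^{-1}w(q_1,Mq_1,\mathrm Q)\Big),
\]
where $\psi_0$ has compact support and equals $1$ on $[-7,7]$. Let $\|V-V_M\|_{C^{10}}\le M^{-2}$ and $|E-\frac12|\le M^{-2}$. On the part of the level $E$ where $p_1>0$ and $|(\mathrm Q,\mathrm P)|\le7$, we have $p_1=1+O(M^{-2})$. With $\alpha=Mq_1$ as the time,
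\[
\frac{d\mathrm Q}{d\alpha}=\mathrm P+O(M^{-2}),\qquad
\frac{d\mathrm P}{d\alpha}=-\mathrm Q-M^{-1}\partial_{\mathrm Q}w(\alpha/M,\alpha,\mathrm Q)+O(M^{-2}).
\]
The errors are estimated in $C^9$ with respect to $(\mathrm Q,\mathrm P)$. Pass to the rotating frame $\mathrm Q=\zeta\cdot e_\alpha$, $\mathrm P=\zeta\cdot e_{\alpha+\pi/2}$. With $q_1$ as the time, $\zeta$ follows the Hamiltonian $w(q_1,Mq_1,\zeta\cdot e_{Mq_1})$, up to $O(1/M)$. Its mean over the fast phase is $\mathcal G$. By first-order periodic averaging, the return map to $q_1=0$ is $O(1/M)$-close to $\phi$ in $C^5$ on the disc $|\zeta|\le5$. It preserves area.

By the twist theorem, this map has an invariant circle in $2\le|\zeta|\le3$. Orbits through the unit disc are therefore trapped for all times, with $p$ close to $(1,0)$. In particular they satisfy the last condition of tameness. Along them $\|D\Phi^t\|\le M^Ce^{C|t|}$. The volume element is $M^{-3}dE\,dt\,d\zeta$, so these orbits lie in an invariant set of volume at most $\sm=CM^{-5}$.

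\smallskip\noindent{\sl The hypotheses of the criterion.} Let $k=\lfloor c\log M\rfloor$ with $c$ small, and multiply the Hamiltonian by $2\pi k$. We are then in case (II) with $R=M^C$, and the trapped orbits are tame.

Let $\cP$ be the part of the unit disc where the exponent of $\phi$ is at least $\lambda_0$, with $\lambda_0>0$ so small that $\cP$ has positive area. For each $E$, Lemma~\ref{persist} applies to the $k$-th iterate $F$ of the return map, with $t=k$, $A=DF$ and $B^t=D\phi^t$, since the errors are at most $e^{Ck}/M$. Let $G$ be the set of points with $|E-\frac12|\le M^{-2}$ whose next crossing of $q_1=0$ lies in the subset of $\cP$ given by that lemma. Then $\meas G\ge\sm/C$.

For $i\le L$, the $ki$-th return occurs at the original time $2\pi ki+O(1)$. The holonomy to it provides the chart required in Lemma~\ref{check}. Thus (H1) and (H2) hold, with a $\chi$ independent of $L$, for every given $L$ once $M$ is large. We choose $N$ so that $\meas G>\sm/N$, then $L$ from Theorem~\ref{crit} with $s=\lceil s'\rceil$, and finally $M$.

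\smallskip\noindent{\sl Probabilities.} The constant term of $V$ is irrelevant, so we give it variance $1$. For large $M$ we can write, in law, $V=V'+M^{-3}g$. Here $g$ has order $s$, and $V'$ is an independent stationary Gaussian field whose variances are at least half those of $V$.

The event $\|V'-V_M\|_{C^{10}}\le\frac12M^{-2}$ has probability at least some $2p_0>0$, uniformly in the class considered. Indeed, it suffices that finitely many coefficients fall in prescribed intervals, and that the independent tail be small. Given such a $V'$, with probability at least $1/2$ we have both $\|g\|_{C^{10}}\le M/2$ and the event of Theorem~\ref{crit}. Then \eqref{concl}, with $Y=X$, gives $\int_X\lambda\,dz>0$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection*{A chaotic double resonance}

We treat the settings of Theorems~\ref{main} and \ref{natural} together. Let $\Lambda=\Z k_1+\Z k_2$ be a primitive lattice of rank two, and let $\Sigma_\Lambda=\{y\in D:\ h'(y)\perp\Lambda\}$. This is a manifold of dimension $n-2$. For $y_0\in\Sigma_\Lambda$, in the notation of \eqref{scaled}, put
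\[
\cK_0=\tfrac12Qp\cdot p+f_\Lambda(y_0,x)=\tfrac12Qp\cdot p+V(k_1\cdot x,k_2\cdot x).
\]
Write $p=P_1k_1+P_2k_2+\hat p$, with $Q\hat p\perp\Lambda$, and $q_i=k_i\cdot x$. Under the flow $\phi^t$ of $\cK_0$ the vector $\hat p$ is constant, and $(P,q)$ follows the system $(*)$ with $A_{ij}=k_i\cdot Qk_j$. Call $y_0$ {\sl chaotic} if this system has $\lambda>0$ on a set of positive volume.

\begin{lemma}\label{exists}
Almost surely, for some $\Lambda$, the chaotic points have positive measure in $\Sigma_\Lambda$.
\end{lemma}
\begin{proof}
The open set $h'(D)$ contains a non-zero multiple of an integer vector. Choose a basis $b_1,\dots,b_n$ of $\Z^n$ with $b_1,b_2$ orthogonal to it. The vectors $k_1=jb_1+b_3$ and $k_2=b_1+jb_2$ generate a primitive lattice $\Lambda_j$, since one of their minors is $-1$. As $k_i/j\to b_i$, the manifold $\Sigma_{\Lambda_j}$ is non-empty for large $j$, and $A/j^2$ stays in a compact set of positive definite matrices.

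The coefficient of $e^{ik\cdot x}$ in $f(y_0,\cdot)$ has variance comparable to $|k|^{-2s'}$, where $s'=s-n/2$ in Theorem~\ref{main} and $s'=s$ in Theorem~\ref{natural}. Multiplying $A$ or $V$ by a positive constant only rescales time. So, after a linear change of $q$, Proposition~\ref{model} applies to $A/j^2$ and $j^{s'}V$, uniformly in $j$ and $y_0$. Each $y_0$ is chaotic with probability at least $p_0$.

By Fubini's theorem, the event $\mathcal A_j$ that the chaotic points have positive measure in $\Sigma_{\Lambda_j}$ has probability at least $p_0$. It depends only on the harmonics with $|k|\ge cj$. Hence $\limsup\mathcal A_j$ is a tail event of probability at least $p_0$. By Kolmogorov's zero--one law its probability is $1$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Let $\beta$ be given by Theorem~\ref{crit} with $d=n$. Put $N_1=\lceil(3n+3)(4/\beta+1)\rceil+1$. Since $N_1\le C(n)\log s$, the field $f$ is almost surely of class $C^{3N_1+n+10}$ if $s\ge s_0(n)$. Fix such an $f$, and a lattice $\Lambda$ as in Lemma~\ref{exists}. Fix an integer $\mathsf F$, large in terms of $h$ and $\|f\|_{C^5}$, and set
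\[
M=\delta^{-1/(3n+3)},\qquad \st=\mathsf F^{-1}\log M,\qquad R=\delta^{-3},\qquad H=(\st/\delta)\,H_\e .
\]
One unit of time for $H$ is $\st$ units of slow time. We are in case (I), with $\sigma=\st\delta\ge1/R$. In the norm $|dy|/\delta+|dx|$, the vector field in slow time has bounded derivative. So $\|D\Phi_H^\theta\|\le C\delta^{-1}e^{C\st}\le R$ for $|\theta|\le1$. Hence, for small $\e$, all points of $\mathcal M_\e$ with energy in a fixed compact subset of $(\min h,E_1)$ are tame.

\smallskip\noindent{\sl Uniform constants.} Almost every $y_0\in\Sigma_\Lambda$ satisfies $|k\cdot\omega|\ge c|k|^{-n-1}$ for some $c>0$ and all $k\in\Z^n\setminus\Lambda$, because the projections of these $k$ on $\Lambda^\perp$ have lengths bounded from below. For chaotic $y_0$ and suitable $E_0$ and $\lambda_0>0$, the $\phi$-invariant set
\[
\cP=\{\cK_0\le E_0,\ \lambda\ge\lambda_0\}
\]
has positive volume. Choose a set $\mathcal Y\subset\Sigma_\Lambda$ of positive measure, relatively compact in $D$, on which $c$, $E_0$, $\lambda_0$ and a lower bound for $\meas\cP$ are uniform. The constants below may depend on $f$, $\Lambda$ and $\mathcal Y$, but not on $\e$, $N$ or $L$.

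\smallskip\noindent{\sl Confinement.} For $y_0\in\mathcal Y$, Lemma~\ref{aver} applies to \eqref{scaled} with $N_1$ steps. Since $\Omega\perp\Lambda$, the function $\bar\cK$ Poisson commutes with $\Omega\cdot p$, so it varies at the rate $O(M^{-N_1})$. As $Q$ is positive definite, orbits starting in $\cP$ stay in $|p|\le C_1$ for slow times
\begin{equation}\label{confine}
|t|\le M^{N_1-1},\qquad\text{and}\qquad M^{N_1-1}\ge\delta^{-4/\beta-1}.
\end{equation}

\smallskip\noindent{\sl Expansion.} The space $\Pi=\{\omega\cdot dp=0,\ Q^{-1}\omega\cdot dx=0\}$ is invariant under $D\phi^t$. The cocycle $B^t=D\phi^t|_\Pi$ is the direct sum of the linearised flow of $(*)$, acting on $\R\Lambda\times Q\R\Lambda$, and of a shear. On $\cP$ its first exponent is at least $\lambda_0$, and its second is $0$. The subtorus of translations of $x$ along $\Lambda^\perp$ commutes with $\phi$ and preserves $\cP$ and $B$.

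By Lemma~\ref{aver} and Gronwall's inequality, for $|t|\le2\st$ the flow of \eqref{scaled} is $O(e^{C\st}/M)$-close in $C^1$ to $\phi^t$ followed by the translation by $t\Omega$. The constant in the exponent depends only on $h$ and $\|f\|_{C^5}$.

Through each point take the section of its energy level on which $Q^{-1}\omega\cdot x$ is constant. It is a graph over $\Pi$ with slope $O(\delta)$, and the vector field is $\delta^{-1}((0,\omega)+O(\delta))$. So the linearised holonomies between these sections are $O(e^{C\st}/M)$-close to $B^t$. For large $\mathsf F$ all these errors are below $e^{-\st}$.

Lemmata~\ref{persist} and \ref{check} now apply, with $b=e^{\lambda_0\st/20}$, a fixed power of $R$. They give a $\chi$, which we take with $1/\chi$ an integer, having the following property. For every $L$ and every $y_0\in\mathcal Y$, if $\e$ is small enough, then (H1) holds on a set $G(y_0)\subset\{|y-y_0|\le C_1\delta\}\times\T^n$ of volume at least $c\,\delta^n$.

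\smallskip\noindent{\sl Applying the criterion.} Let $N$ be large, and take $L$ from Theorem~\ref{crit}. For small $\e$, the points $y_0$ for which $G(y_0)$ is available have outer measure at least half that of $\mathcal Y$. A maximal $3C_1\delta$-separated set of such points has between $c\,\delta^{2-n}$ and $C\delta^{2-n}$ elements. Let $G$ be the union of the corresponding sets $G(y_0)$. Then
\[
G\subset D\times\T^n,\qquad \meas G\ge c_2\,\e ,
\]
and by \eqref{confine}, (H2) holds with $\sm=C_2\,\e$, $C_2\ge1$. The constants $c_2$ and $C_2$ do not depend on $N$. We take $N\ge2C_2/c_2$.

Suppose that the event \eqref{event} holds. The choice $Y=X\cap\{\lambda=0\}$ shows that $\lambda>0$ on a subset of $G$ of volume at least $c_2\e/2$. The choice $Y=X\cap\mathcal M_\e$ shows that the integral of the exponent of $H$ is at least $c\,\e\log R$. The exponents of $H_\e$ are those of $H$ multiplied by $\delta/\st$, and $\log R\ge\st$. This proves \eqref{lower}, with $c$ independent of $N$.

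\smallskip\noindent{\sl The exceptional set.} The event \eqref{event} is specified by $\e$ and by the three integers $\mathsf F$, $1/\chi$, $N$. For fixed integers and small $\e$, it fails with probability at most $\e^N$. Apply Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma on the intervals $(0,2^{-j})$. Almost surely, for all triples at once, the parameters in $(0,\e)$ at which it fails have measure $O(\e^{N-1})$. Let $\mathcal X$ be the set of small $\e$ for which \eqref{lower} fails. Since $N$ is arbitrary, $\mathcal X$ is flat. \qed

\subsection*{Proof of Theorem \ref{natural}}

Take $E_1=1$, and construct $G$ as above for an open set $D'$ relatively compact in $D$. We are now in case (II), with $\mathsf a=\st/\delta$. A point of $G$ fails to be tame only if $\inf|y_t+y_{t'}|<1/R=\e^{3/2}$. Apply Theorem~\ref{crit} to $G\cap X$. On the event \eqref{event}, the points of $G$ which are tame and have $\lambda=0$ have volume at most $c_2\e/2$.

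By the Borel--Cantelli lemma, almost surely \eqref{event} holds at $\e=1/j$ for all large $j$. For a general $\e$, let $j=\lfloor1/\e\rfloor$. The dilation $y\mapsto\sqrt{j\e}\,y$ conjugates the flow of $H_{1/j}$ to that of $H_\e$, up to a constant change of time. Its ratio tends to $1$, and the theorem follows. \qed

\subsection*{Proof of Theorem \ref{upper}}

Let $F$ be the time-one map in slow time. In the norm $|dy|/\delta+|dx|$ we have $\|DF\|\le C$. We must show that the integral of the exponent of $F$ is $O(\delta^2)$.

Let $M$ run over the numbers $2^jM_0$, with $M_0$ large, and put $T=T(M)=M^{6n+3}$. Let $\mathcal R_M$ be the set of $|y|\le3$ such that $|k\cdot h'(y)|<M^{2n+1}\delta$ for two independent integer vectors $k$ of length at most $M$. The $C\delta$-neighbourhood $\mathcal R_M^+$ of this set has measure at most $CM^{6n+2}\delta^2$. For $M\ge1/\delta$ it is the whole ball.

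Divide the actions into cubes of side $\delta$. The points over cubes with centre in $\mathcal R_{M_0}$ are declared {\sl bad}. For any other cube, with centre $y_0$, take $M$ such that $y_0\in\mathcal R_{2M}\setminus\mathcal R_M$. Lemma~\ref{aver} applies to \eqref{scaled} with a lattice $\Lambda$ of rank one.

Let $e$ be a unit vector in $\R\Lambda$, and $\mathcal N=\Omega\cdot p+\bar\cK$. The flow of $\mathcal N$ reduces to a system with one degree of freedom, in the variables $\mathrm J=e\cdot p$ and $\theta=e\cdot x$. The other components of $p$ are constant. We have $\partial_{\mathrm J}^2\mathcal N\ge c$, and $\mathcal N$ differs by $O(1)$ from a uniformly convex function of $p$. So, by conservation of $\mathcal N$, orbits starting over the cube stay in $|p|\le C$.

The speed $\mathsf v=|(\partial_{\mathrm J}\mathcal N,\partial_\theta\mathcal N)|$ has bounded oscillation, and it changes by a bounded factor in unit time. The set $\{\mathsf v\le T^{-2}\}$ has volume $O(T^{-2})$. Hence $\mathsf v\ge T^{-2}/C$ throughout $[0,T]$, except for a fraction $C/T$ of the initial points over the cube. We declare these points bad too.

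Along the other orbits, the reduced variational equation is triangular in the frame formed by the unit tangent and the unit normal to the orbit. The diagonal entries of its fundamental matrix are ratios of values of $\mathsf v$. All other components are obtained by quadratures. So the derivative of the flow of $\mathcal N$ is at most $T^C$ over every subinterval of $[0,T]$, with an absolute exponent $C$. If the number $N$ in Lemma~\ref{aver} is large in terms of $n$, variation of constants gives the same bound, and the same confinement, for the true flow. This fixes $l(n)$.

Now define
\[
\varphi=C\,\mathbf 1_{\rm bad}+C\sum_M\frac{\log T(M)}{T(M)}\,\mathbf 1_{\mathcal R^+_{2M}\times\T^n},
\qquad\text{so that}\qquad
\int\varphi\,dz\le C\delta^2\Big(1+\sum_M\frac{\log M}M\Big)\le C\delta^2 .
\]
Each $z\in\mathcal M_\e$ has a time $t(z)$, equal to $1$ if $z$ is bad and to $T$ otherwise, such that
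$\log\|DF^{t(z)}(z)\|\le\sum_{0\le i<t(z)}\varphi(F^iz)$. For fixed $\e$ these times are bounded. Concatenating them, we see that the exponent is at most the Birkhoff average of $\varphi$. Its integral is thus at most $\int\varphi\,dz$. \qed

\appendix
\section{Proofs of the elementary lemmata}

\subsection*{Proof of Lemma \ref{aver}}
Put $l_j=3N+n+10-2j$. Suppose that, after $j$ steps, the Hamiltonian is $\Omega\cdot p+\bar\cK_j+\mathcal F_j$, up to $O(M^{-N})$ in $C^3$, with $\mathcal F_j=O(M^{-j})$ in $C^{l_j}$. At the start $\bar\cK_0=0$ and $\mathcal F_0=\cK$.

Set $\bar\cK_{j+1}=\bar\cK_j+(\mathcal F_j)_\Lambda$. The other harmonics of $\mathcal F_j$ with $|k|>M$ are $O(M^{-N})$ in $C^3$, and are put aside. Those with $|k|\le M$ have a sum $\mathcal F'$ which is $O(M^{n-j})$ in $C^{l_j}$. Dividing them by $ik\cdot\Omega$, we solve $\{\Omega\cdot p,S\}=-\mathcal F'$, with $S=O(M^{-n-1-j})$ in $C^{l_j}$. The time-one map of $S$ leaves the remainder
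\[
\mathcal F_{j+1}=\int_0^1\{\bar\cK_{j+1}+t\mathcal F',S\}\circ\Phi_S^t\,dt=O(M^{-j-1})\quad\text{in } C^{l_{j+1}},
\]
on a domain whose radius is smaller by $1/N$. We stop after $N$ steps. \qed

\subsection*{Proof of Lemma \ref{aval}}
Write $A_i\zeta=\|A_i\|(e_i\cdot\zeta)e_i'+O(b|\zeta|)$, with unit vectors $e_i$ and $e_i'$. The third alignment condition gives $|e_{i+1}\cdot e_i'|\ge1/(2b)$. If two points of $U$ differ by $\zeta$, their images under $P_i$ differ by
\[
\zeta'=\|A_i\|(e_i\cdot\zeta)e_i'+O(b|\zeta|).
\]
If $|e_i\cdot\zeta|\ge|\zeta|/(4b)$, then $|\zeta'|\ge b^8|\zeta|$, and $\zeta'$ makes an angle $O(b^{-8})$ with $\pm e_i'$. Hence $|e_{i+1}\cdot\zeta'|\ge|\zeta'|/(4b)$.

So $w\mapsto w_j$ expands distances between points of $\mathcal T$ on a line parallel to $e_0$ by at least $b^{8j}$. On such a line, the set $\{|w_j|\le t\}$ has length at most $2tb^{-8j}$. The integral of $(\varrho/|w_j|)^{1/2}$ over a subset of length at most $2\varrho$ is therefore at most $C\varrho\, b^{-4j}$. Integrate over the lines. \qed

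\subsection*{Proof of Lemma \ref{persist}}
Let $\eta=\meas\cP/(4L+8)$. By the theorems of Oseledets and Egorov, there is a compact set $\cP'\subset\cP$, invariant under the group, with $\meas(\cP\setminus\cP')\le\eta$, on which $t^{-1}\log s_i(B^t)$, $i=1,2$, converge uniformly to the exponents.

Put $\cP''=\cP'\cap\phi^{-t}\cP'$, so that $\meas(\cP'\setminus\cP'')\le\eta$. The exponents are constant along orbits. Hence, for large $t$ and $z\in\cP''$, the pair $A(z),A(Fz)$ is $e^{\lambda_0t/20}$-aligned.

The set $F\cP''$ lies in the $e^{-t}$-neighbourhood of $\cP'$, whose volume tends to that of $\cP'$. So $\meas(F\cP''\setminus\cP'')\le2\eta$ for large $t$. Since $F$ preserves volume, the points with $F^iz\in\cP''$ for all $0\le i\le L$ have volume at least $\meas\cP-(2L+2)\eta\ge\frac12\meas\cP$. \qed

\end{document}
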